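# A short proof of homological mirror symmetry for projective K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reprove the theorem of Hacking and Keating that the Fukaya category of a K3 surface with integral Kähler class is the derived category of its mirror. All primitive degrees $2n\ge4$ are treated at once, using 22 Lagrangian spheres in a single elliptic K3 surface. Their $A_\infty$-structure depends on three power series. We determine the mirror from one thin holomorphic strip and the arithmetic of isogenies of Tate curves. Degree 2 follows by a variant of the same argument.

## 1. Introduction

Let $K=\mathbb C((q))$, with valuation $v$. Let $(X,\omega)$ be a K3 surface with a Kähler form whose class is $k$ times a primitive integral class of square $2n$. Let $\mathcal F(X,\omega)$ be its split-closed derived Fukaya category over $K$, as in [S3, §8] and [HK, §4].

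Let $Y$ be a type III K3 surface with split mixed Hodge structure, $2k^2n$ triple points and $|H^3(Y,\mathbb Z)|=k$. Let $\mathcal Y$ be its semistable smoothing to which all line bundles extend, with generic fibre $\mathcal Y_\eta$ over $K$.

**Theorem 1** (Hacking–Keating [HK, Theorem 1.2]). *There are a $\mathbb C$-algebra automorphism $\psi$ of $\mathbb C[[q]]$ and a $K$-linear $A_\infty$-equivalence $\psi^*D^b\mathrm{Coh}(\mathcal Y_\eta)\simeq\mathcal F(X,\omega)$.*

For $c\neq0$, the *Inose surface* $Z(a,b,c)$ is the K3 surface birational to
$$\xi^2+\eta^3-3a\eta-2b+\zeta+c/\zeta=0.\tag{1}$$
With $E_4,E_6,\Delta$ the usual normalised modular forms, put
$$Z_n(q)=Z\big(E_4(q)E_4(q^n),\ E_6(q)E_6(q^n),\ 1728^2\Delta(q)\Delta(q^n)\big).$$
Theorem 1 follows immediately from the next two statements.

**Theorem 2.** *There is a $K$-linear equivalence $\mathcal F(X,\omega)\simeq D^b\mathrm{Coh}\,Z_n(\tilde q^{\,k})$ for some uniformiser $\tilde q$ of $K$. If $n\ge2$, one can take $\tilde q=q$.*

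**Proposition 3.** *$\mathcal Y_\eta\cong Z_n(\hat q^{\,k})$ for some uniformiser $\hat q$.*

### Previous work

Seidel [S3] proved the quartic case. Sheridan and Smith [SS] treated Greene–Plesser mirrors, including the double plane. Bai and Haney [BH] construct fully faithful mirror functors for certain toric degenerations.

The only proof of Theorem 1 in all degrees that I know is that of [HK]. It uses mirror symmetry for log Calabi–Yau surfaces, sectorial descent for wrapped Fukaya categories, a classification of Lagrangian sections, a Gross–Siebert construction of a Kähler compactification, symplectic cohomology, and automatic generation. None of these is used here, nor is any result proved in [HK] or any known case of Theorem 1. We bypass, and do not reprove, the large volume limit theorem of [HK].

### What is new

Our elliptic K3 surface is itself of Greene–Plesser type. From Lekili and Ueda [LU] we take the idea of classifying all $A_\infty$-structures on the Floer algebra of the vanishing cycles. From Seidel [S1, S3] we take generation by monodromy, and the device of pushing a real sphere off a divisor in two ways. A similar pair of spheres appears in [HK]. The new steps are:

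1. One category over a two-variable ring contains the Fukaya categories for all $n\ge2$ as specialisations.
2. A trace argument converts one thin strip into a divisibility for one parameter of the mirror.
3. Lagrangian spheres force an isogeny of degree $n$ on the mirror side. Letting $n$ vary then determines the mirror completely.

The last step also gives the exact parameter $\tilde q=q$ for $n\ge2$, which [HK] leaves undetermined.

### Two classical facts

Attach to $Z(a,b,c)$ the elliptic curves $C_1,C_2$, over the algebraic closure, whose invariants $J_i=j(C_i)/1728$ satisfy
$$J_1J_2=a^3/c,\qquad (J_1-1)(J_2-1)=b^2/c.\tag{2}$$

**(I)** [In, CD] Over $\mathbb C$, the function $\zeta$ is an elliptic fibration with a section and two $II^*$ fibres, which span $U\oplus E_8^2$. The orthogonal complement is Hodge isometric to $H^1(C_1)\otimes H^1(C_2)$, and it determines $\{J_1,J_2\}$. Hence, over $\mathbb C$ or $\bar K$, the Néron–Severi lattice is $U\oplus E_8^2\oplus(\mathrm{Hom}(C_1,C_2),-2\deg)$.

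**(T)** [Ta] An elliptic curve over $\bar K$ with $v(J)<0$ is a Tate curve, whose parameter $q_1$ satisfies $1/J=1728q_1+O(q_1^2)$. Homomorphisms between Tate curves correspond to pairs $(i,j)\in\mathbb Z^2$ with $q_1^i=q_2^j$, and have degree $ij$.

If $ab\ne0$, the triples with the same $\{J_1,J_2\}$ are $(\rho^2a,\rho^3b,\rho^6c)$. Rescaling (1) shows that the surface depends only on $\rho$ modulo squares. Units of $\mathbb C[[q]]$ are squares, so:

$(*)$ *Over $K$, an Inose surface with $v(a)=0$ and $b\neq0$ is determined by $\{J_1,J_2\}$.*

## 2. Algebra

Let $F=x^2+y^p+z^r$. We treat two cases in parallel: (E) for $n\ge2$, and (S) for $n=1$.

| Case | $(p,r)$ | $W_u$ | $R$ |
|---|---|---|---|
| (E) | $(3,12)$ | $F-3a\,yz^4w^4-2b\,z^6w^6+c\,w^{12}$ | $\mathbb C+q\,\mathbb C[t][[q]]$ |
| (S) | $(6,6)$ | $F+3a\,y^2z^2w^2+c\,w^6$ | $\mathbb C[[q]]$ |

Here $u=(a,b,c)$ or $(a,c)$. The ring $R$ is local, and complete for the filtration by order in $q$. "Reduction" means passage to its residue field $\mathbb C$.

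Consider the grid quiver with vertices $(i,j)$, for $0\le i\le p-2$ and $0\le j\le r-2$, and with arrows raising $i$ or $j$ by one. Let $A^0$ be its path algebra modulo two kinds of relation: squares commute, and two consecutive parallel arrows compose to zero. Let
$$A=A^0\oplus(A^0)^\vee[-2]$$
be the trivial extension.

The grid is simply connected, so every automorphism of $A^0$ fixing the vertices is inner. Consequently $A$ is the only graded algebra $A^0\oplus A^2$ in which each $A^2(\alpha,\alpha)$ is a line and both products between $A^0(\alpha,\beta)$ and $A^2(\beta,\alpha)$ are perfect pairings.

Grade the variables by the group
$$L=\langle\vec x,\vec y,\vec z,\vec w\rangle\big/\big(2\vec x=p\vec y=r\vec z=\vec x+\vec y+\vec z+\vec w=:\vec h\big).$$
Then $W_u$ has degree $\vec h$. Let $MF_u$ be the dg category of $L$-graded matrix factorisations of $W_u$, in which $[2]=(\vec h)$. Let $O$ be the Koszul factorisation of the ideal $(x,y,z,w)$. Let $\mathcal B_u$ be the full subcategory on the objects
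$$O_{ij}=O(-i\vec y-j\vec z)[i+j]$$
indexed by the grid. It is defined for $u$ in any commutative $\mathbb C$-algebra.

The modules $\mathbb C[x]/x^2$, $\mathbb C[y]/y^p$ and $\mathbb C[z]/z^r$ are perfect over the hypersurface ring, so they vanish in $MF_u$. Their composition series show that the $O_{ij}$ generate every $O(l)$.

On cohomology, the morphisms between twists of $O$ form a Clifford algebra [Dy]. Its generators are $\theta_x:O\to O(-\vec x)[1]$ and likewise $\theta_y,\theta_z,\theta_w$, and only $\theta_x$ has nonzero square. Compare degrees in $L/\vec h=\mathbb Z/2\times\mathbb Z/p\times\mathbb Z/r$, where $\vec w=(-1,-1,-1)$. The morphisms among the $O_{ij}$ are spanned by $1,\theta_y,\theta_z,\theta_y\theta_z$ in degree 0, and by their products with $\theta_x\theta_w$ in degree 2. So $\mathcal B_u$ has cohomology algebra $A$.

Rescaling $w$ gives a further grading, the *weight*. On $A$ it counts $\theta_w$, so it is half the degree. Assign weight $m$ to the parameter in front of $w^m$. In a weight-homogeneous minimal model of $\mathcal B_u$ over $\mathbb C[u]$, the odd products vanish, and $\mu_u^{2m+2}$ is homogeneous of weight $m$ in $u$. In particular $\mathcal B_0\simeq A$ is formal.

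The next lemma is essentially a case of the algebraic result [LU, Theorem 1.6].

**Lemma 4.** *Let $\mathcal A$ be an $R$-linear $A_\infty$-category with finite free morphism complexes, whose reduction has cohomology $A$. Then $\mathcal A\simeq\mathcal B_u$ for some $u$ with entries in $R$. Over $\mathbb C$, the category $\mathcal B_u$ is not formal if $a\ne0$.*

*Proof.* We use the formula for the Hochschild cohomology of graded matrix factorisations ([BFK]; see [LU, §§3–4]). Weight by weight, $HH^*(A)$ is a sum over the elements
$$g=(g_x,g_y,g_z,g_w),\qquad g_x^2=g_y^p=g_z^r=g_xg_yg_zg_w=1.$$
For each $g$, form the tensor product of one factor per variable:

- a variable $\xi$ moved by $g$ contributes $\mathbb C\partial_\xi$;
- a fixed $x$, $y$ or $z$ contributes $\mathbb C$, $\mathbb C[y]/y^{p-1}$ or $\mathbb C[z]/z^{r-1}$ respectively;
- a fixed $w$ contributes $\mathbb C[w]\oplus\mathbb C[w]\partial_w$.

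Keep the elements whose $L$-degree is a multiple $i\vec h$. With $\nu$ factors $\partial$, such an element has cohomological degree $\nu+2i$. A monomial of degree $\vec h$ in the sector $g=1$ is the class of the corresponding first-order deformation of $F$.

We compute $HH^2$ in weights $\ge0$. Then $g_w=1$, so $g$ moves 0, 2 or 3 variables. Apart from the terms of $F$, the monomials of degree $\vec h$ are:

- in case (E), $xyzw,\ y^2z^2w^2,\ xz^3w^3,\ yz^4w^4,\ z^6w^6,\ w^{12}$;
- in case (S), $xyzw,\ y^2z^2w^2,\ w^6$.

The case $\nu=0$ gives exactly the monomials of $W_u-F$. If $\nu=2$, multiplying by $xyzw$ gives a monomial of degree $\vec h$ involving just $w$ and one other variable. This must be $z^6w^6$ in case (E). But then $g_x=-1$ and $g_y^3=g_xg_y=1$, which is impossible. The case $\nu=4$ occurs only in weight $-1$. So the parameters $u$ give a basis of $HH^2$ in weights $\ge0$.

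Since $A$ is concentrated in even degrees and $R$ is local, $\mathcal A$ has a minimal model on $A\otimes R$. Since $HH^2$ vanishes in weight 0, we can make its product standard, order by order in $q$.

Suppose its operations agree with those of $\mathcal B_u$ in arities below $2m+2$. The difference in arity $2m+2$ is a Hochschild cocycle of weight $m$. Changing the parameter of weight $m$, if there is one, makes this difference a coboundary without affecting lower arities. A gauge transformation of arity $2m+1$ then removes it. Induction on $m$ proves the first claim.

If $a\ne0$, the first higher product of $\mathcal B_u$ has nonzero Hochschild class, which obstructs formality. ∎

**Lemma 5.** *Let $u$ have entries in $K$.*

1. *In case (E), if $c\ne0$, there is a fully faithful functor $\mathrm{Perf}\,\mathcal B_u\to D^b\mathrm{Coh}\,Z(a,b,c)$. It is an equivalence if $J_1\ne J_2$.*
2. *In case (S), if $c(a^3+c)\ne0$, then $\mathrm{Perf}\,\mathcal B_u\simeq D^b\mathrm{Coh}\,Z(a^2,-a^3-c,c^2)$. This surface has $J_1=J_2=-a^3/c$.*

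*Proof.* Since $\vec h$ is the sum of the degrees of the variables, Orlov's theorem [Or, BFK] gives $MF_u\simeq D^b\mathrm{Coh}\,\mathcal Z$, where
$$\mathcal Z=[(\{W_u=0\}\setminus0)/\mathrm{Hom}(L,\mathbb G_m)].$$
This stack has trivial canonical bundle and trivial generic stabiliser. If it is smooth, the $O(l)$ split-generate [Dy, BFK].

In case (E), the chart $zw\ne0$ is the surface (1), with $\xi=x/(zw)^3$, $\eta=y/(zw)^2$ and $\zeta=z^6/w^6$. The stack is smooth outside this chart. The chart has at worst $A_1$ and $A_2$ points. These occur exactly when $b=\pm a^{3/2}\pm c^{1/2}$, that is, when $J_1=J_2$.

The space $\bigoplus_i\mathrm{Hom}(Q,O(l)[i])$ is finite-dimensional for every $Q$, so $O(l)$ is a perfect complex on the Gorenstein stack $\mathcal Z$. Pullback to the crepant resolution of the singular points is fully faithful on perfect complexes.

In case (S), the stack is smooth. In the coordinates $x_1=x/(yzw)$, $y_1=y^6/(yzw)^2$, $z_1=z^6/(yzw)^2$, its equation is
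$$x_1^2+3a+y_1+z_1+c/(y_1z_1)=0.$$
The birational substitution $\zeta=y_1z_1^2$, $\eta=a+z_1(1+c/\zeta)$, $\xi=x_1(\eta-a)$ gives (1) with the stated coefficients.

Finally apply the derived McKay correspondence [KV, CT]: a smooth projective orbifold surface with trivial canonical bundle is derived equivalent to the minimal resolution of its coarse space. The kernel is canonical, hence defined over $K$. The resolution is the Inose surface, by uniqueness of minimal models. ∎

A twisted complex over $\mathcal B_u$ has a *multiplicity vector*, which counts with signs the occurrences of each $O_\alpha$.

**Lemma 6.** *Let $u$ have entries in $R$, and let $T_\pm$ be twisted complexes over $\mathcal B_u$ with different multiplicity vectors. Suppose there are morphisms $T_-\rightleftarrows T_+$ in $H^0$ whose two composites both equal $\lambda\cdot\mathrm{id}$, with $\lambda\in R$. Then $c$ divides $\lambda$.*

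*Proof.* Work over $R/(c)$. There $W_u\in(x,y,z)^2$, so the ideal $(x,y,z)$ has a Koszul factorisation $P$. Put $P_{ij}=P(-i\vec y-j\vec z)[i+j]$. The degree comparison above, now without $\theta_w$, shows that $\hom(P_\alpha,O_\beta)$ is homotopy equivalent to $A^0(\alpha,\beta)\otimes R/(c)$.

The matrix $\dim A^0(\alpha,\beta)$ is unitriangular. So for some $\alpha$, the perfect complexes $\hom(P_\alpha,T_\pm)$ have different Euler characteristics $\chi_\pm\in\mathbb Z$. The two composites have equal supertraces, so $\lambda\chi_+=\lambda\chi_-$. Hence $\lambda=0$ in $R/(c)$. ∎

## 3. Symplectic geometry

Besides the construction and invariance of Fukaya categories, we use three results from Floer theory.

**(F1)** For a Lagrangian sphere $V$, the Dehn twist $\tau_V(N)$ is isomorphic to the algebraic twist $\mathrm{Cone}(CF(V,N)\otimes V\to N)$. This holds in exact manifolds [S2, §17] and in K3 surfaces [S3, §9].

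**(F2)** [FU, Theorem 1.1] A Morsification of $F$ has a distinguished basis of vanishing cycles $V_\alpha$ whose directed Floer algebra is $A^0$, after shifting gradings. By Poincaré duality and the characterisation of $A$ in §2, their full Floer cohomology algebra is $A$.

**(F3)** ([Oh]; [S3, §8]) For sufficiently small Hamiltonian push-offs of a Lagrangian, the polygons of small area stay in a Weinstein neighbourhood and compute the cup product. All other polygons have larger area.

### 3.1 Vanishing spheres

Give $x,y,z$ the degrees $r/2,r/p,1$. Let $\mathcal P$ be the connected space of polynomials $G$ of weighted degree $r$ whose top part has an isolated critical point. Put $M_G=G^{-1}(0)$.

Let $X_G$ be the closure of $M_G$ in $\mathbb P(r/2,r/p,1,1)$, whose last coordinate is $w$. In case (E), resolve its $A_1$ point $z=w=0$. Then $X_G$ is smooth at infinity, and it is a K3 surface whenever $M_G$ is smooth.

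- In case (S), the divisor $D=\{w=0\}$ is ample, of square 2.
- In case (E), $\pi=[z:w]$ is an elliptic fibration with irreducible fibres. The complement of $M_G$ is the union of a section $s$ and the smooth fibre $f$ over $w=0$. For $n\ge2$, the class $s+(n+1)f$ is primitive and ample, of square $2n$. Put $D=s+3f$.

Moduli spaces of primitively polarised K3 surfaces are connected. By Moser's theorem, it suffices to prove Theorem 2 for one Kähler form in $k$ times each of these classes.

Equip a smooth $M_G$ with a Kähler form having an exhausting potential. Its Liouville completion is independent of this choice and locally constant in $G$ [CE]. We can therefore transport Lagrangian spheres along paths in $\mathcal P$, preserving their exact Floer theory.

A *vanishing sphere* is the vanishing cycle of a path in $\mathcal P$ ending at a surface with one node. After a perturbation, all polynomials on the path are Morse with distinct critical values. The sphere is then a vanishing cycle of a single Lefschetz fibration $G$, along some path in $\mathbb C$. That path is homotopic to a loop followed by a distinguished path. Hence *every vanishing sphere is obtained from some $V_\alpha$ by a word in the twists $\tau_{V_\beta}^{\pm1}$*.

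### 3.2 Two spheres

For small $\epsilon>0$, let $X\supset M$ be the member of our family given by
$$x^2+y^p+y^2z^4+z^{r-2}w^2+2w^r=\epsilon z^r.$$
Work in the chart $z=1$. At $\epsilon=0$, the only singularity is a node at the origin. For $\epsilon>0$, the real locus has a small spherical component $S$ there.

Choose a Kähler form $\omega_D$ in the class $D$ that is reversed by complex conjugation. Then $S$ is Lagrangian. The function $w|_S$ is real and Morse, with two critical points.

The Hamiltonian flow of $\mathrm{Re}\,w$ is, up to sign, the gradient flow of $\mathrm{Im}\,w$. Flow $S$ for a short time in each direction, to get spheres $S_\pm$ graded compatibly with $S$. On $S_\pm$ we have $\pm\mathrm{Im}\,w>0$, except at the two critical points, where $w$ is real and nonzero. Thus $S_\pm\subset M$, and they meet transversally in exactly these two points.

**Lemma 7.** *The $S_\pm$ are vanishing spheres, and $[S_+]\ne[S_-]$ in $H_2(M)$.*

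*Proof.* Move the curve at infinity from $w=0$ to $w=\mp i\delta$, for small $\delta>0$. Then flow $S_\pm$ back to $S$, and let $\epsilon$ decrease to 0. Throughout, the curve at infinity is smooth and misses the sphere. After a linear change in $(z,w)$, this is a path in $\mathcal P$ along which the sphere shrinks to the node.

The isotopy from $S_-$ to $S_+$ sweeps out a class in $H_3(X,M)\cong H^1(X\setminus M)$. This class is dual to the circle $S\cap\{w=0\}$ in the curve $x^2+y^2+y^p=\epsilon$, which has genus 1 or 2. The circle double covers a segment joining two branch points, so it is nonseparating and the class is nonzero. Since $H_3(X)=0$, its boundary $[S_+]-[S_-]$ is nonzero. ∎

### 3.3 One category for all degrees

On $M$ write $\omega_D=d\vartheta$, where $\vartheta=d^c\varphi$ and $\varphi$ is the exhausting potential defined by $D$. Choose a regular sublevel set $M'$ of $\varphi$ containing all $V_\alpha$ and $S_\pm$ in its interior.

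In case (S), put $\omega_1=\omega_D$, and ignore $t$ and $\mathbb D$ below. In case (E), choose a small disc $\mathbb D$ of regular values around $\pi(f)$, with $\pi^{-1}(\mathbb D)$ disjoint from $M'$. Choose a nonnegative 2-form $\beta$ of integral 1 supported in $\mathbb D$, and put
$$\omega_n=\omega_D+(n-2)\pi^*\beta\qquad(n\ge2).$$
This is a Kähler form in the class $s+(n+1)f$, and it equals $\omega_D$ on $M'$.

Use Hamiltonian perturbations supported inside $M'$, with zero Hamiltonian for the transverse pairs $(S_\pm,S_\mp)$. Use $\omega_D$-compatible almost complex structures that equal the integrable one near $\partial M'$ and over $\mathbb D$. They are compatible with every $\omega_n$. The two constrained regions miss the Lagrangians and contain no holomorphic spheres, so the usual transversality arguments apply.

Count each polygon $P$ with weight
$$q^{P\cdot D}\,t^{P\cdot f}.$$

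*These counts lie in $R$.* Positivity of intersections gives $P\cdot f\ge0$. If $P$ stays in $M'$, both exponents vanish. Otherwise let $\Sigma$ be the part of its domain mapping outside $M'$, moving the level set slightly to make it transverse. By Stokes' theorem,
$$P\cdot D=\int_\Sigma P^*\omega_D-\int_{\partial\Sigma}P^*\vartheta.$$
The first integral is positive. The second is the integral of the outward normal derivative of $\varphi\circ P$, which is nonpositive. So $P\cdot D\ge1$. This is the argument of [AS, Lemma 7.2]. Gromov compactness gives finiteness at each order in $q$.

We obtain an $R$-linear $A_\infty$-category $\mathcal C$ with objects $V_\alpha,S_\pm$. Its reduction is their exact Fukaya category in $M$.

For a power series $g$, write $g_n=g(q,q^{n-2})$; in case (S), write $g_1=g$. We have
$$\int P^*\omega_n-\int_{\partial P}\vartheta=P\cdot D+(n-2)\,P\cdot f.$$
So the specialisation $g\mapsto g_n$ turns $\mathcal C$ into a full subcategory of $\mathcal F(X,\omega_n)$. Multiplying $\omega_n$ by $k$ replaces $q$ by $q^k$.

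Let $\mathcal A\subset\mathcal C$ be the subcategory on the $V_\alpha$. By (F2) and Lemma 4, we can fix $u$ with entries in $R$ such that $\mathcal A\simeq\mathcal B_u$.

**Proposition 8.** *The parameter $c$ divides an element $\lambda\in R$ of the form*
$$\lambda=\pm q^3t+O(q^4)\ \text{ in case (E)},\qquad\lambda=\pm q+O(q^2)\ \text{ in case (S)}.$$

*Proof.* Each of $CF(S_-,S_+)$ and $CF(S_+,S_-)$ has one generator in degree 0 and one in degree 2. Let $e,e'$ be the generators of degree 0, and write $e'e=\lambda\cdot\mathrm{id}$. Associativity applied to $ee'e$ gives $ee'=\lambda\cdot\mathrm{id}$.

To find the leading term of $\lambda$, extend scalars to $\mathbb C[t^{\pm1}]((q))$, where the almost complex structures need no constraint. Changing them multiplies $e$ and $e'$ by factors $1+O(q)$, because a nonconstant continuation strip from a point to itself has positive area.

By (F3), the leading term is therefore $\pm$ the weight of a thin strip. Up to orientation, that strip is homologous to the one swept out, during the isotopy from $S_-$ to $S_+$, by an arc joining the two critical points. It meets $\{w=0\}$ once and misses $s$. So its weight is $q^3t$, respectively $q$. The inverse weight is excluded because $\lambda\in R$.

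By Lemma 7, each $S_\pm$ is obtained from some $V_\alpha$ by a word in Dehn twists. Apply the same word of algebraic twists over $R$, to get a twisted complex $T_\pm$ over $\mathcal A$. By the Picard–Lefschetz formula, its multiplicity vector expresses $[S_\pm]$ in the basis $[V_\alpha]$ of $H_2(M)$. So the two vectors differ.

By (F1), $T_\pm\cong S_\pm$ after reduction. The reduction of the finite free complex $\hom(T_\pm,S_\pm)$ thus has cohomology only in even degrees. So the isomorphism lifts to a cocycle over $R$, which is an isomorphism by Nakayama's lemma. Now apply Lemma 6. ∎

### 3.4 Generation

**Proposition 9.** *The $V_\alpha$ split-generate $\mathcal F(X,k\omega_n)$. Hence*
$$\mathcal F(X,k\omega_n)\simeq\mathrm{Perf}\,\mathcal B_{u_n(q^k)}.$$

*Proof.* The smooth $X_G$, with our ample class and the volume form $\mathrm{Res}(dx\,dy\,dz/G)$, form a family of graded symplectic manifolds. For a Morse $G$, the monodromy $\phi$ of $X_{G-\tau}$ around a large circle in $\tau$ is the product of the twists $\tau_{V_\alpha}$.

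This loop is freely homotopic to the loop $F-\tau$, $|\tau|=1$. The $r$-fold iterate of the latter is trivialised by the weighted circle action. That action rotates the volume form with weight $r/2+r/p+1-r=-1$. So $\phi^r$ is isotopic to a shift $[\pm2]$.

For any Lagrangian brane $N$ and any $m\ge1$, (F1) now gives a morphism $N\to\phi^{rm}(N)\cong N[\pm2m]$ whose cone is generated by the $V_\alpha$. For large $m$, this morphism vanishes for degree reasons. Then $N$ is a summand of a shift of the cone. Seidel states (F1) over $\bar K$, but split-generation is unaffected by extending the field. ∎

**Lemma 10.** *In case (E), the lattice $[\omega_n]^\perp\cong U^2\oplus E_8^2\oplus\langle-2n\rangle$ is spanned by Lagrangian spheres.*

*Proof.* The $V_\alpha$ span the image of $H_2(M)$, which is $\Lambda=\langle s,f\rangle^\perp\cong U^2\oplus E_8^2$. We have $[\omega_n]^\perp=\Lambda\oplus\mathbb Z\gamma$, where $\gamma=s+(1-n)f$ has square $-2n$. Choose $\delta\in\gamma+\Lambda$ with $\delta^2=-2$. It remains to represent $\pm\delta$ by a Lagrangian sphere, which is a standard hyperkähler rotation.

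By the Torelli theorem, surjectivity of the period map and Moser's theorem, we may move the period $\Omega$ anywhere in its component of the period domain of $[\omega_n]^\perp$, away from the root hyperplanes. We may also take $\omega_n$ Ricci-flat. Choose $\mathrm{Im}\,\Omega$ very general subject to being orthogonal to $\delta$.

The rotated complex structure with holomorphic form $\mathrm{Im}\,\Omega+i\omega_n$, suitably normalised, has Picard lattice $\mathbb Z\delta$. By Riemann–Roch and adjunction, $\pm\delta$ is the class of a smooth rational curve. This curve is $\omega_n$-Lagrangian. ∎

## 4. Proof of Theorem 2 for $n\ge2$

We are in case (E). Whenever $c_n\ne0$, let $C_1,C_2$ be the elliptic curves attached to $u_n$ by (2).

**Lemma 11.** *If $c_n\neq0$, the degree form on $\mathrm{Hom}(C_1,C_2)\otimes\mathbb Q$ represents $n$. If in addition some $v(J_i)<0$, then both curves are Tate curves, and $q_1^i=q_2^j$ for some positive integers with $ij=n$.*

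*Proof.* By Proposition 9 and Lemma 5, $\mathcal F(X,\omega_n)$ embeds in $D^b\mathrm{Coh}\,Z(u_n)$. The intersection form and the Mukai pairing both equal minus the Euler form. So Lemma 10 gives an isometric embedding of $\Lambda\oplus\langle-2n\rangle$ in the geometric Mukai lattice $U\oplus NS$. By (I), this lattice is $\Lambda\oplus H$, where $H=(\mathrm{Hom}(C_1,C_2),-2\deg)$.

Let $H'$ be the orthogonal complement of the embedded copy of $\Lambda$. It represents $-2n$. By Witt cancellation $H'_{\mathbb Q}\cong H_{\mathbb Q}$, which proves the first claim.

In particular the curves are isogenous. If one is a Tate curve, so is the other, and $H$ has rank one. As $\Lambda$ is unimodular, $H$ and $H'$ have the same determinant, so $H\cong H'$. Thus there is an isogeny of degree $n$, and (T) applies. ∎

We need one elementary observation. Let $0\ne g\in\mathbb C[[q,t]]$, and let $\kappa q^it^j$ be its term with least $j$, and then least $i$. Then
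$$g_n=\kappa\,q^{\,i+j(n-2)}+\text{higher terms}\qquad\text{for all large }n.\tag{3}$$
The series $\lambda$ of Proposition 8 contains the monomial $q^3t$. Hence
$$v(c_n)\le v(\lambda_n)\le n+1\qquad\text{for all large }n.\tag{4}$$

**Step 1: the curves are Tate curves for all large $n$.** Apply (3) to $a,b,c$ and use (2). Either some $v(J_i)<0$ for all large $n$, or for all large $n$ the curves have good reductions $\bar C_1,\bar C_2$ that are independent of $n$.

Suppose the latter. Reduction of homomorphisms preserves degrees. By Lemma 11, the degree form on $\mathrm{Hom}(\bar C_1,\bar C_2)\otimes\mathbb Q$ represents all large integers, hence all positive rationals. This is impossible in rank at most 1. In rank 2, the form would be the norm form of an imaginary quadratic field, and inert primes are not norms.

**Step 2: leading terms.** Let $n$ be a large prime. By Lemma 11, we can order the curves so that $q_2=q_1^n$. Then $J_1$ and $J_2$ have different valuations, so they are not conjugate over $K$. Hence they lie in $K$, and $v(q_1)$ is a positive integer. By (2) and (4),
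$$n+1\le(n+1)\,v(q_1)=v(c_n)-3v(a_n)\le v(\lambda_n)\le n+1.$$
So equality holds throughout. It follows that $v(q_1)=1$, and that $a$ and $\lambda/c$ are units of $R$. Since $v(\lambda_n)$ is unbounded, $t$ divides $\lambda$. Therefore
$$c=q^3t\cdot(\text{unit of }R).$$

By (2), the numbers $1/J_i$ are the roots of
$$a^3\varrho^2-d\varrho+c=0,\qquad d=a^3-b^2+c.$$
For our prime $n$, their sum has valuation 1. So $v(d_n)=1$, and $d/q$ is a unit of $\mathbb C[[q,t]]$.

Substitute $\varrho=q\varrho'$ and apply Hensel's lemma in $\mathbb C[[q,t]]$. The two roots are $q$ times a unit and $q^2t$ times a unit. The corresponding Tate parameters are thus
$$q_1=q\,U_1,\qquad q_2=q^2t\,U_2,\qquad U_1,U_2\in\mathbb C[[q,t]]^\times.$$

**Step 3: $U_1=U_2=1$.** For any $n\ge3$, the specialised parameters have valuations $1$ and $n$. In Lemma 11 this forces $i=nj$, so $(i,j)=(n,1)$. Hence
$$(U_2)_n=\big((U_1)_n\big)^n\qquad\text{for all }n\ge3.$$
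Constant terms for two consecutive values of $n$ give $U_1(0,0)=U_2(0,0)=1$. Taking logarithms gives $(\log U_2)_n=n(\log U_1)_n$. By (3), the leading coefficient of the specialisation of a nonzero series is eventually independent of $n$. So both logarithms vanish.

We have proved that
$$a^3/c=J(q)J(q^2t),\qquad b^2/c=(J(q)-1)(J(q^2t)-1).$$
After clearing denominators, these are identities in $R$. They can therefore be specialised for every $n\ge2$, including $n=2$.

So $u_n(q^k)$ has the distinct invariants $J(q^k)$ and $J(q^{kn})$, and its first entry is a unit. By $(*)$, its Inose surface is $Z_n(q^k)$. Proposition 9 and Lemma 5 give
$$\mathcal F(X,k\omega_n)\simeq D^b\mathrm{Coh}\,Z_n(q^k).\qquad∎$$

## 5. Proof of Theorem 2 for $n=1$

We are in case (S). The reduction $\mathcal B_{u(0)}$ is the exact Fukaya category of the $V_\alpha$. We show that $c(0)=0$ and $a(0)\ne0$. This is also contained in [LU, Theorem 1.7], by a different argument.

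**Claim: $c(0)=0$.** Let $K_0$ be the Grothendieck group of twisted complexes over $\mathcal B_{u(0)}$. Euler characteristics of Floer cohomology with the cocores of a Weinstein structure on $M$ recover homology classes. So the $[V_\alpha]$ are independent in $K_0$.

The three composition series of §2 present $K_0$ as a quotient of
$$\mathbb Z[L/\vec h]/(N_x,N_y,N_z),$$
where $N_\xi$ is the sum of the elements of the subgroup generated by $\vec\xi$. This group is free on the $[O_\alpha]$, so it equals $K_0$.

If $c(0)\ne0$, the module $\mathbb C[w]/w^6$ is also perfect, so $N_w=0$ in $K_0$. But the character
$$(\vec x,\vec y,\vec z,\vec w)\mapsto(-1,e^{\pi i/3},e^{2\pi i/3},1)$$
kills $N_x,N_y,N_z$ and does not kill $N_w$. This proves the claim.

**Claim: $a(0)\ne0$.** Let $G$ be a Morsification of $x^2+y^3+z^{12}$ by affine-linear terms, and put
$$G_\varepsilon=G+(\varepsilon y+z^2)^6-z^{12}.$$
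In the coordinates $(x,\ y'=\varepsilon y+z^2,\ z)$, of degrees $(3,1,1)$, its top part is $x^2+y'^6-z^6/\varepsilon^3$. So it lies in the space $\mathcal P$ of case (S).

As $\varepsilon\to0$, it converges to $G$ on compact sets, and the 22 compact thimbles of $G$ persist. Hence a Liouville domain containing the 22 spheres of case (E) embeds in $M$, taking them to vanishing spheres $V'_\alpha$. Their exact $A_\infty$-algebra is unchanged by the embedding. By Step 2 of §4 and Lemma 4, it is not formal.

Suppose $a(0)=0$. Then $u(0)=0$, so $\mathcal B_{u(0)}$ carries the weight grading. Algebraic twists preserve weights. By §3.1 and (F1), a minimal model for the $V'_\alpha$ therefore inherits a weight grading, in which each $HF^2(V'_\alpha,V'_\alpha)$ has weight 1.

The weights of the arrows form a cocycle on the grid. By shifting the weights of the objects, we can make them all zero. The perfect pairings then put the whole degree 2 part in weight 1. Thus weight is half the degree. Since $\mu^m$ preserves weight and has degree $2-m$, it vanishes for $m\ne2$. This contradicts non-formality, and proves the claim.

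Proposition 8 now gives $v(c)=1$. So $-a^3/c$ has a simple pole. After the substitution $q\mapsto q^k$, it equals $J(\tilde q^{\,k})$ for some uniformiser $\tilde q$. Proposition 9, Lemma 5(2) and $(*)$ give $\mathcal F(X,k\omega_1)\simeq D^b\mathrm{Coh}\,Z_1(\tilde q^{\,k})$. ∎

## 6. Proof of Proposition 3

Regard $\mathcal Y$ as a family over a small disc, so that $\mathcal Y_\eta$ is defined over the field $K'$ of convergent Laurent series. Let $H$ be the integral $H^2$ of a smooth fibre, with monodromy $e^N$. We use the following results of Friedman and Scattone [FS, §§1, 3, 4].

- There are a primitive isotropic vector $\gamma$ and a vector $\delta\in\gamma^\perp$ with $Nx=(x\cdot\gamma)\delta-(x\cdot\delta)\gamma$. The square $\delta^2$ is the number of triple points.
- Restriction $H^2(Y,\mathbb Z)\to\ker N=\{\gamma,\delta\}^\perp$ is onto, and maps $W_0$ into $\mathbb Z\gamma$.
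- The mixed Hodge structure is split exactly when $H^2(Y,\mathbb Z)=W_0\oplus\mathrm{Pic}\,Y$.

**The lattice.** Let $k'$ be the divisibility of $\delta$ in $\gamma^\perp/\gamma$. The formula for $N$ shows that $H^3(\partial\mathcal Y)=\mathrm{coker}(e^N-1)$ has torsion $(\mathbb Z/k')^2$. Since $H^3(Y)$ is finite and $H^4(Y)$ is free, $H_3(Y)=0$. Duality then gives an exact sequence
$$0\to H^3(Y)\to H^3(\partial\mathcal Y)\to H_2(Y)\to H^4(Y).$$
So this torsion also has order $|H^3(Y)|^2$, and $k'=k$.

Let $P\subset H$ be the image of $\mathrm{Pic}\,\mathcal Y$. Since all line bundles extend, $\ker N=\mathbb Z\gamma+P$. The lattice $P$ is orthogonal to $\gamma$ and contains a vector of positive square. By the Hodge index theorem, $\gamma$ is not algebraic on any smooth fibre, so the sum is direct.

As $H$ is unimodular and even, there is an isotropic $\gamma'\perp P$ with $\gamma\cdot\gamma'=1$. We may take $\delta\in\{\gamma,\gamma'\}^\perp\cong U^2\oplus E_8^2$. Primitive vectors of equal square in this lattice are equivalent, by Eichler's criterion. So there is a hyperbolic pair $e,e'$ with
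$$\delta=k(e+ne'),\qquad P=U\oplus E_8^2\oplus\mathbb Z(e-ne').$$

**The periods.** The period is orthogonal to $P$, so it can be normalised as
$$\gamma'+\tau e+n\tau e'-n\tau^2\gamma=e^{\tau N/k}\gamma'.$$
By the nilpotent orbit theorem, $e^{2\pi i\tau}=\hat q^{\,k}$ for a coordinate $\hat q$ on the disc. The Hodge structure on $\langle\gamma,\gamma',e,e'\rangle$ is the tensor product of those of the elliptic curves with periods $\tau$ and $n\tau$.

Since $\tau$ is not constant, $P$ is the geometric Picard lattice of $\mathcal Y_\eta$, and all its classes are defined over $K'$. After reflections in roots, the summand $U\oplus E_8^2$ gives an elliptic fibration with a section and two $II^*$ fibres, all defined over $K'$. Placing these fibres at $0$ and $\infty$ puts the Weierstrass equation in the form (1).

By (I), the invariants are $J(\hat q^{\,k})$ and $J(\hat q^{\,kn})$. So $\mathcal Y_\eta$ is either $Z_n(\hat q^{\,k})$ or its twist by $\rho=\hat q$.

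**The twist.** At $\hat q=0$, the equation of $Z_n$ becomes
$$\xi^2=(\eta+1)^2(2-\eta)-\zeta.$$
Fix a small $\varepsilon>0$. For small $\hat q$, the torus $|\eta+1|=\varepsilon$, $|\zeta|=\varepsilon^3$ lifts to the surface, with $\xi$ close to $\sqrt3(\eta+1)$. The period of $d\eta\wedge d\zeta/(\xi\zeta)$ over this torus is single-valued and nonzero.

In the twisted family, the corresponding period is multiplied by $\hat q^{-1/2}$. So the monodromy of the twisted family has eigenvalue $-1$. The monodromy of $\mathcal Y$ is unipotent, so $\mathcal Y_\eta\cong Z_n(\hat q^{\,k})$. ∎

Theorem 1 follows by taking $\psi$ to be the automorphism with $\psi(\hat q)=\tilde q$.
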